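\documentclass[11pt, letterpaper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Tree}{\mathcal{T}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Plant}{\mathcal{D}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\dkl}{D_{\mathrm{KL}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}

\title{DecreaseKeys are Expensive for Small Blocks Too:\\ Tight Bounds for External Memory Priority Queues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a priority queue that processes $N$ Insert, ExtractMin and DecreaseKey operations using disk blocks of $B$ words and a main memory of $M$ words. Eenberg, Larsen and Yu proved that it needs $\Omega((1/B)\lg B/\lg\lg N)$ I/Os per operation when $N\ge M^{4+\eps}$. Jiang and Larsen achieved $O((1/B)\lg N/\lg\lg N)$ and left the gap open. We close it by raising the lower bound to $\Omega((1/B)\lg N/\lg\lg N)$ for all $B\ge\lg N$ and $N\ge M^{1+\eps}$. More generally, for every $B$ and every $M$ up to a constant fraction of $N$, we prove a lower bound of
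\[
\Omega\left(\frac1B+\frac{1}{\lg\lg N}\,\lg\Big(1+\frac{\lg^2(N/M)}{B\lg N}\Big)\right).
\]
The bound holds in the cell probe model, even for Monte Carlo data structures. We also give a Las Vegas priority queue that matches it, up to the additive cost of external mergesort, whenever $B\le N^{1-\eps}$ and the main memory holds a large enough constant number of blocks.
\end{abstract}

\section{Introduction}
A priority queue stores a set of distinct keys, each with a priority, under the following operations:
\begin{itemize}
\item \textbf{Insert}($k,p$): Store the new key $k$ with priority $p$.
\item \textbf{ExtractMin}: Report a key of least priority together with that priority, and remove it.
\item \textbf{DecreaseKey}($k,p$): For a stored key $k$, replace its priority by $p$ if $p$ is smaller. The old priority is not part of the input.
\end{itemize}
In internal memory the last operation is the cheap one, and Fibonacci heaps~\cite{FT87} perform it in constant amortized time. When the data lives on disk, supporting it is known to slow the priority queue down. This paper determines by how much.

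\paragraph{External Memory Data Structures.}
In the model of Aggarwal and Vitter~\cite{AV88}, a machine has a main memory of $M$ words and a disk divided into blocks of $B$ words. Moving one block between the two is an I/O, and only I/Os are counted. We consider sequences of at most $N$ operations on an initially empty queue, with keys and priorities in $[N]=\{1,\dots,N\}$ and with words of $w$ bits, $2\lg N\le w=O(\lg N)$. A priority queue has \emph{cost} $t$ if it spends at most $tN$ I/Os in expectation on every such sequence. A lower bound on the cost is thus also a lower bound on the largest of the three expected amortized operation costs. Throughout, $\eps>0$ is an arbitrary constant and $C_0$ is a sufficiently large constant.

\paragraph{Priority Queues in External Memory.}
Without DecreaseKey, one can achieve the per-element cost of mergesort, $O((1/B)\lg_{M/B}N)$~\cite{FJKT99}. With DecreaseKey, Kumar and Schwabe~\cite{KS96} achieved $O((1/B)\lg N)$, motivated by shortest path computations. Eenberg, Larsen and Yu~\cite{ELY17} showed that some loss is unavoidable: Las Vegas priority queues have cost $\Omega((1/B)\lg B/\lg\lg N)$ when $N\ge M^{4+\eps}$. Jiang and Larsen~\cite{JL19} then lowered the upper bound to $O((1/B)\lg(N/B)/\lg\lg N)$, for keys in $[N]$ and $M>B\lg^{0.01}N$. These bounds meet only when $B=N^{\Omega(1)}$, and for polylogarithmic $B$ the lower bound is the trivial $\Omega(1/B)$. Jiang and Larsen asked whether the numerator $\lg B$ can be achieved.

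Our main result shows that it cannot. Define
\[
\Gamma=\frac{1}{\lg\lg N}\,\lg\Big(1+\frac{\lg^2(N/M)}{B\lg N}\Big).
\]

\begin{theorem}\label{thm:main}
Let $N\ge C_0M$ and $B\ge1$. Consider a randomized priority queue that, on every sequence of at most $N$ Insert, ExtractMin and DecreaseKey operations, gives only correct answers with probability at least $2/3$. Its cost is $\Omega(1/B+\Gamma)$, even in the cell probe model. In particular, if $N\ge M^{1+\eps}$, its cost is
\[
\Omega\Big(\frac1B\cdot\frac{\lg N}{\lg\lg N}\Big)\ \text{ for } B\ge\lg N,
\qquad\text{and}\qquad \Omega(1)\ \text{ for } B\le\lg^{1-\eps}N.
\]
\end{theorem}

For $B\ge\lg N$ this improves on~\cite{ELY17} by a factor $\lg N/\lg B$, and it proves that the priority queue of Jiang and Larsen is optimal when $N\ge M^{1+\eps}$. One might expect the answer for general parameters to be $\min\{1,(1/B)\lg(N/M)/\lg\lg N\}$, and regard the shape of $\Gamma$ as an artifact of the proof. Our second result shows that $\Gamma$ is the right expression.

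\begin{theorem}\label{thm:upper}
Let $B\le N^{1-\eps}$ and $C_0B\le M\le N$. There is a Las Vegas priority queue supporting Insert, ExtractMin and DecreaseKey with cost $O((1/B)\lg_{M/B}N+\Gamma)$.
\end{theorem}

The condition $B\le N^{1-\eps}$ follows from either of the usual assumptions $M\ge B^2$ and $N\ge M^{1+\Omega(1)}$.

\begin{corollary}\label{cor:tight}
Let $B\le N^{1-\eps}$ and $N\ge C_0M$. The optimal cost is $\Theta(1/B+\Gamma)$ if (i) $M\ge BN^{\eps}$, or if (ii) $B\ge\lg N$ and $M\ge B\lg^{\eps}N$.
\end{corollary}
\begin{proof}
In case (i) the sorting term is $O(1/B)$. In case (ii), either $M\ge N^{1-\eps/2}$ and (i) applies with $\eps/2$, or $\Gamma=\Theta((1/B)\lg N/\lg\lg N)$ dominates the sorting term.
\end{proof}

For example, when $M=\sqrt N$ and $B=\lg N/\lg\lg N$, the optimal cost is $\Theta(\lg\lg\lg N/\lg\lg N)$. When $M\ge N/2^{\sqrt{\lg N\lg\lg N}}$, it is $O(1/B)$, so DecreaseKey comes for free. Where the sorting term dominates $1/B+\Gamma$, we do not determine the optimal cost. There the complexity of sorting integers is itself unknown.

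\paragraph{Related Work.}
Iacono, Jacob and Tsakalidis~\cite{IJT19} perform Insert and DecreaseKey at the cost of sorting by making ExtractMin much slower. Brodal et al.~\cite{BGI25} obtain $O(1/B)$ I/Os per Insert in the absence of DecreaseKey. For dictionaries, the limits of buffering were established by Verbin and Zhang~\cite{VZ10} and by Iacono and P\v{a}tra\c{s}cu~\cite{IP12}.

Our lower bound follows the plan of Eenberg, Larsen and Yu. The tree-shaped operation sequence, the embedded set intersection problem, and the separate accounting of information in two phases are their ideas. Charging probes to nodes of a tree over time is due to P\v{a}tra\c{s}cu and Demaine~\cite{PD06}. We also use cell sampling~\cite{PTW10,Lar12} and the pseudotranscripts of Prabhakaran and Prabhakaran~\cite{PP16}. Ko~\cite{Ko26} recently combined cell sampling with information arguments in a different communication game. Our data structure borrows from~\cite{JL19} the idea of routing signals by short fingerprints and verifying them later, and from~\cite{IP12} the idea of using shorter keys in smaller subproblems. Trading redundancy for fewer block reads is the subject of indexability theory~\cite{HKMPS02}.

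\section{Two-Phase Pseudotranscripts}\label{sec:game}
We prove Theorem~\ref{thm:main} in the cell probe model~\cite{Yao81}. The disk consists of cells of $Bw$ bits with addresses in $[2^w]$. An operation adaptively \emph{probes} cells, reading each one and possibly overwriting it. Computation is free, and $Mw$ bits of main memory are carried from one operation to the next.

In~\cite{ELY17}, two players simulate the priority queue. Bob has a set of keys that are inserted, Alice has a smaller set of keys that are later deleted, and the subsequent ExtractMins reveal the intersection. In phase one Alice runs the deletions and asks Bob for cells. In phase two Bob runs the extractions and asks Alice for cells. The two sets are independent, so they are almost always disjoint. This explains the numerator $\lg B$: fingerprints of $O(\lg B)$ bits rule out all but a $1/B$ fraction of Alice's keys, and Bob can afford to ask about the rest one by one.

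We instead plant a few common elements. A short fingerprint can refute a match but cannot confirm one, so Alice has to send many bits about every planted key. We will show that she cannot tell which keys are planted. She therefore has to send many bits about a large fraction of all her keys.

\paragraph{Hard distribution $\Plant^n_{U,K,q}$ for planted set intersection.}
There are $n$ independent rows $(X_j,Y_j,H_j)$. In row $j$, Bob receives a uniform vector $Y_j\in[U]^K$. Independently, $H_j=1$ with probability $q$ and $H_j=0$ otherwise. If $H_j=1$, the row is a \emph{hit}, and Alice's key $X_j$ is the entry of $Y_j$ in a uniformly random column. If $H_j=0$, then $X_j$ is an independent uniform element of $[U]$. We write $X,Y,H$ for the $n$-tuples and put $V=(Y,H)$.

\medskip
When $B$ is small, the players cannot even afford to exchange the addresses they probe. We therefore give up on having a protocol and keep only the rectangle property of its transcript.

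\begin{definition}
A \emph{two-phase pseudotranscript} is a pair of random variables $Z=(Z_1,Z_2)$, independent of $H$ given $(X,Y)$, such that for each $Z^*\in\{Z_1,Z\}$ there are non-negative functions $g_A,g_B$ with
\[
\Pr[Z^*=z\mid X=x,Y=y]=g_A(z,x)\,g_B(z,y).
\]
It has \emph{information cost} $(a_1,b_1,a_2,b_2)$ if
\[
\begin{aligned}
I(X;Z_1\mid V)&\le a_1n, &\qquad I(V;Z_1\mid X)&\le b_1n,\\
I(X;Z_2\mid V,Z_1)&\le a_2n, & I(V;Z_2\mid X,Z_1)&\le b_2n.
\end{aligned}
\]
It \emph{detects hits with error $\gamma$} if Bob can compute bits $\hat H_1,\dots,\hat H_n$ from $(Y,Z)$ and fresh randomness such that, for every $j$, $\Pr[\hat H_j=1\mid H_j=1]\ge1/5$ and $\Pr[\hat H_j=1\mid H_j=0]\le\gamma$.
\end{definition}

\begin{lemma}\label{lem:comm}
Let $0<q\le1/2$ and $0<\gamma\le1/100$. Suppose a two-phase pseudotranscript for $\Plant^n_{U,K,q}$ detects hits with error $\gamma$ and has information cost $(a_1,b_1,a_2,b_2)$ with $b_1\le q^2K$. Then
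\[
q+\frac{4(a_1+a_2)+2}{\lg(1/\gamma)}\ \ge\ 2^{-40(1+a_1+b_2/q)}.
\]
\end{lemma}

In the main case we will have $a_1=O(1)$, $b_2=O(q)$ and $q,\gamma=o(1)$. The lemma then says that Alice reveals $\Omega(\lg(1/\gamma))$ bits per row in phase two, although only a $q$ fraction of the rows are hits. The exponential on the right is the source of the outer logarithm in $\Gamma$. We prove the lemma in Section~\ref{sec:comm}, after deriving Theorem~\ref{thm:main} from it.

\section{Planted Set Intersection to Priority Queues}\label{sec:reduction}
For the rest of the paper, $N$ is sufficiently large and
\[
L=\lg(N/M),\qquad \xi=\frac{L^2}{Bw}\le L.
\]
Consider a priority queue of cost $t$ as in Theorem~\ref{thm:main}, and any distribution on operation sequences. By Markov's inequality and $2/3+1/4<1$, we can fix the random coins so that the resulting deterministic queue $\Q$ errs with probability at most $1/2$ and makes at most $4tN$ probes in expectation. We give $\Q$ an operation counter, so that it can find the coins of the current operation. Its main memory then fits in $m=2Mw$ bits.

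The term $1/B$ is easy. Insert $\lfloor N/2\rfloor$ fixed keys with independent uniform priorities, and extract them all. With probability at least $1/4$, $\Q$ is correct and makes at most $16tN$ probes. In that case the priorities are determined by the main memory after the Inserts and the sequence of cell contents read afterwards. Hence $m+16tNBw\ge\lfloor N/2\rfloor\lg N-2$, and $t=\Omega(1/B)$ because $N\ge C_0M$.

If $L<\sqrt{\lg N}$ then $\Gamma=O(1/B)$ and we are done. So assume $L\ge\sqrt{\lg N}$, which gives $w=O(L^2)$. It remains to prove that $t=\Omega(\lg(1+\xi)/\lg L)$.

\paragraph{Hard Distribution.}
Set
\[
h=\Big\lfloor\frac{L}{20\lg L}\Big\rfloor,\qquad K=\lceil L\rceil^4,\qquad \beta=hK,\qquad U=\lfloor N/L\rfloor .
\]
Then $\beta\le L^5$ and $\beta^h\le2^{L/4}$. We use keys from $[2U]$. For $0\le i\le h+1$, we say that key $k$ is \emph{in class $i$} if its priority is $2Ui+k$. These priorities are distinct and lie in $[N]$. To \emph{touch} a key means to decrease it to class $0$, call ExtractMin, and insert it again in class $h+1$.

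Let $\Tree$ be a complete $\beta$-ary tree of height $h$. Each leaf performs $m$ touches. A node $v$ of height $i\ge1$ thus has $n_i=m\beta^{i-1}$ touches below each child. We give $v$ a matrix $Y^v$ with $n_i$ rows and $K$ columns, whose entries are independent and uniform in $[U]$. The operations of $v$ are the following.
\begin{enumerate}
\item \emph{Open:} Decrease every entry of $Y^v$ to class $i$.
\item Perform the operations of the children of $v$, from left to right.
\item \emph{Close:} Insert the dummy keys $U+1,\dots,U+n_iK$ in class $i$. Call ExtractMin once for each key in class $i$. Insert the keys of $[U]$ removed in this way in class $h+1$.
\end{enumerate}
The sequence is defined by the correct answers, whatever $\Q$ reports.

Each touch independently chooses a \emph{type}, which is $0$ with probability $1/2$ and is each $i\in[h]$ with probability $1/(2h)$. A touch of type $0$ uses a fresh uniform key from $[U]$. For a touch of type $i\ge1$, let $v$ be its ancestor of height $i$, and suppose it is the $j$th touch below the relevant child of $v$. It \emph{selects} a uniformly random position in row $j$ of $Y^v$ and uses the key found there.

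Say that a key is \emph{mentioned} in a subtree if it is touched there or occurs in one of its matrices. A \emph{survivor} of $v$ is a key of $Y^v$ that is not mentioned in the subtree of any child of $v$.

\begin{property}\label{prop:tree}
Suppose that when a node $v$ of height $i$ starts, the queue holds exactly the keys $[U]$, all in classes above $i$. Then all operations of $v$ are legal. Afterwards the queue again holds $[U]$, the keys mentioned in the subtree of $v$ are in class $h+1$, and all other priorities are unchanged. If $i\ge1$, the first $n_iK$ ExtractMins closing $v$ return all survivors of $v$ and no other key of $[U]$.
\end{property}
\begin{proof}
This is clear for a leaf. For an internal node, induction applies to each child in turn. So when $v$ closes, no key is in a class below $i$, and class $i$ consists of the at most $n_iK$ survivors followed by the $n_iK$ dummies.
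\end{proof}

In particular, the operations of a subtree are determined by its own matrices and touched keys. The tree has $m\beta^h$ touches, which cause three operations each. It also has $m\beta^h$ matrix entries, which cause at most five each. Its total number of operations is therefore at most
\[
n_\Tree:=8m\beta^h\le N2^{-L/2}.
\]
The full sequence inserts all of $[U]$ in class $h+1$ and then runs $r=\lfloor N/(2n_\Tree)\rfloor$ independent copies of $\Tree$. It has at most $N$ operations, and we fix $\Q$ for this distribution.

\subsection{Finding a Node for Embedding}
\paragraph{Fixing a Tree.}
Let $\mathcal C_k$ be the event that $\Q$ makes no error before the $k$th tree, so $\Pr[\mathcal C_k]\ge1/2$. Let $e_k$ indicate an error during the $k$th tree, and let $T_k$ count the probes made during it. There is at most one first error, so
\[
\sum_{k=1}^r\E\Big[\mathbf 1_{\mathcal C_k}\Big(e_k+\frac{T_k}{4tN}\Big)\Big]\le2.
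\]
Hence some $k$ and some outcome of the first $k-1$ trees give $e_k+T_k/(4tN)$ conditional expectation at most $4/r\le16n_\Tree/N$. Fix them. We are left with a single random tree $\Tree$, run from a fixed state. On this tree $\Q$ errs with probability at most $16\cdot2^{-L/2}$, and its number of probes $T$ satisfies $\E[T]\le64tn_\Tree$.

\paragraph{Assigning Probes to Nodes.}
For a node $c$ with parent $v$, let $\Pc$ be the set of cells probed during the operations of $c$. Let $\Lc$ and $\Rc$ be the sets of cells probed during the operations of $v$ that come before and after those of $c$, respectively. Let $n$ be the number of touches below $c$.

\begin{lemma}\label{lem:node}
Some non-root node $c$ satisfies
\[
\E\Big[|\Pc|+h|\Pc\cap\Lc|+h|\Pc\cap\Rc|+\frac{|\Lc|+|\Rc|}{\beta}\Big]=O(tn).
\]
\end{lemma}
\begin{proof}
Sum over all $c$. We have $\sum|\Pc|\le hT$ and $\sum(|\Lc|+|\Rc|)\le\beta hT$. A cell of $\Pc\cap\Lc$ has two consecutive probes during $v$ of which only the later is during $c$. This pair of probes determines $c$, so $\sum|\Pc\cap\Lc|\le T$. Symmetrically, $\sum|\Pc\cap\Rc|\le T$. The left-hand sides thus sum to at most $4h\E[T]=O(thm\beta^h)$, while the values of $n$ sum to $hm\beta^h$.
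\end{proof}

\subsection{Embedding the Communication Game}
Fix the node $c$ from Lemma~\ref{lem:node}, its parent $v$, and the height $i$ of $v$. Let $q=1/(h+1)$ and $(X,Y,H)\sim\Plant^n_{U,K,q}$.

\paragraph{Populating $\Tree$.}
Call a touch below $c$ \emph{active} if its type is $0$ or $i$. An active touch has type $i$ with probability exactly $q$. Let $W$ record which touches are active, all random choices of all other touches, and all matrices except $Y^v$. Draw $W$ independently of $(X,Y,H)$. Set $Y^v=Y$, and let the $j$th touch below $c$ use the key $X_j$ if it is active. This produces the right distribution on $\Tree$. By Property~\ref{prop:tree}:
\begin{itemize}
\item $W$ determines the operations before $v$ opens;
\item $(W,X)$ determines the operations of $c$;
\item $(W,Y)$ determines the operations of $v$ before $c$. It also determines those after $c$, up to and including the first $nK$ ExtractMins closing $v$. We call the latter \emph{Bob's run}.
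\end{itemize}

\paragraph{The Two-Phase Pseudotranscript.}
Let $S_0$ contain each address independently with probability $p=1/(\beta hL^2)$, and let $S=S_0\cup\Pc$. The sample $S_0$ serves to hide Alice's probes. Let $Q\subseteq S\cap\Rc$ be the set of cells of $S$ that are probed in Bob's run. Define
\[
\begin{aligned}
Z_1&=(W,\ S,\ \text{the main memory and the contents of $S$ when $c$ starts}),\\
Z_2&=(Q,\ \text{the main memory and the contents of $Q$ when $c$ ends}).
\end{aligned}
\]
From $(X,Z_1)$ Alice can simulate $\Q$ on the operations of $c$. From $(Y,Z)$ Bob can simulate his run, because $c$ changes no cell outside $S$.

We check the factorization. For a value $z_1$, let $g_B(z_1,y)$ indicate that $W$ and $y$ lead to the main memory and cell contents listed in $z_1$. To define $g_A(z_1,x)$, simulate $c$ on $x$ from the listed data. If the simulation tries to leave $S$, set $g_A(z_1,x)=0$. If it finishes with probe set $P\subseteq S$, set
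\[
g_A(z_1,x)=\Pr[W]\cdot p^{|S|-|P|}(1-p)^{2^w-|S|},
\]
where $\Pr[W]$ is the probability of the listed value of $W$. When $g_B=1$, the simulation agrees with the true execution as long as it stays in $S$. So $g_Ag_B=\Pr[Z_1=z_1\mid x,y]$.

For a value $(z_1,z_2)$, multiply $g_A$ by the indicator that Alice's simulation ends with the main memory and the contents of $Q$ listed in $z_2$. Multiply $g_B$ by the indicator that Bob's run, simulated from this data, probes exactly the cells $Q$ within $S$. Given $Z_1=z_1$, induction on Bob's probes shows that $Z_2=z_2$ if and only if both indicators are $1$. Thus $Z$ is a two-phase pseudotranscript.

\paragraph{Detecting Hits.}
Bob sets $\hat H_j=1$ if row $j$ of $Y$ has a position that is selected by no touch outside $c$, and whose key $\Q$ does not report in the first $nK$ ExtractMins closing $v$.

Condition on $H_j=1$. The $j$th touch below $c$ is active with probability at least $1/2$. Independently, with probability at least $1-\beta/(2hK)=1/2$, no touch outside $c$ selects the position from which $X_j$ was taken. If both happen and $\Q$ is correct, then $\hat H_j=1$. So $\Pr[\hat H_j=1\mid H_j=1]\ge1/4-16\cdot2^{-L/2}/q\ge1/5$.

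Now suppose that $H_j=0$, $\hat H_j=1$ and $\Q$ is correct. Then some position in row $j$ is selected by no touch at all, and yet its key is not a survivor. That key must coincide with another matrix entry or with a fresh key. Such a coincidence has probability at most $Kn_\Tree/U$. Hence
\[
\Pr[\hat H_j=1\mid H_j=0]\le2\big(16\cdot2^{-L/2}+Kn_\Tree/U\big)\le\gamma:=2^{-L/3}.
\]

\paragraph{Analysis.}
Assume for contradiction that the priority queue has cost
\[
t=s/\lg L,\qquad\text{where } s=\eta\lg(1+\xi)
\]
and $\eta\le1$ is a small positive constant. The constants hidden below do not depend on $\eta$. Note that $s\le2\xi$, so
\begin{equation}\label{eq:bits}
tBw/h=O(sL/\xi)=O(L).
\end{equation}
Since $S_0$ is independent of the execution, Lemma~\ref{lem:node} gives $\E|S\cap\Lc|\le\E|\Pc\cap\Lc|+p\E|\Lc|=O(tn/h)$. In the same way, $\E|Q|=O(tn/h)$. We now bound the four information costs.

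\emph{Alice, phase one.} Given $(V,W)$, the set $S$ determines $Z_1$. Given also $X$, the distribution of $S$ has divergence $|\Pc|\lg(1/p)$ from that of $S_0$. Mutual information is at most the expected divergence from any fixed distribution. So $I(X;Z_1\mid V)\le\E|\Pc|\lg(1/p)$, and we may take $a_1=O(s)$.

\emph{Bob, phase one.} Let $\Lambda$ consist of the main memory and the addresses and contents of $S\cap\Lc$ when $c$ starts. The contents of all cells outside $\Lc$ at that time are determined by $W$, and every cell of $\Pc\cap\Lc$ is listed in $\Lambda$. So from $(X,W,S_0,\Lambda)$ one can simulate $c$, find $\Pc$, and reconstruct $Z_1$. As $(W,S_0)$ is independent of $(X,V)$,
\[
I(V;Z_1\mid X)\le\Ent(\Lambda)=O(m+Bw\cdot tn/h),
\]
where $\Ent$ denotes entropy. By~\eqref{eq:bits} and $m\le n$, we may take $b_1=O(L)\le q^2K$.

\emph{Alice, phase two.} Likewise $\Ent(Z_2)=O(m+Bw\cdot tn/h)$, so we may take $a_2=O(1+sL/\xi)$.

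\emph{Bob, phase two.} The pair $(X,Z_1)$ determines $\Pc$, and together with $Q$ it determines $Z_2$. We bound the entropy of $Q\cap\Pc$ by its cross entropy with a random subset of $\Pc$ of density $q$. We describe $Q\setminus\Pc\subseteq S_0\cap\Rc$ by listing its addresses. This gives
\[
I(V;Z_2\mid X,Z_1)\le\E|\Pc\cap\Rc|\lg(1/q)+2q\E|\Pc|+1+(w+1)p\E|\Rc|.
\]
The first two terms are $O(qsn)$. The last two are $O(qn)$, because $n\ge h$ and $tw=O(L^2)$. So we may take $b_2=O(q(1+s))$.

\paragraph{Deriving the Lower Bound.}
We insert these values in Lemma~\ref{lem:comm}, using $q=O(\lg L/L)$ and $s=O(\lg L)$. For a constant $C$ independent of $\eta$, we get
\[
C\Big(\frac{\lg L}{L}+\frac{s}{\xi}\Big)\ge2^{-C(1+s)}=2^{-C}(1+\xi)^{-C\eta}.
\]
Take $\eta\le1/(2C)$ and multiply by $\sqrt{1+\xi}$. Since $\xi\le L$ and $\ln(1+\xi)\le\xi/\sqrt{1+\xi}$, it follows that
\[
C\Big(\frac{\sqrt{1+L}\,\lg L}{L}+2\eta\Big)\ge2^{-C}.
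\]
This is false when $\eta$ is small enough and $N$ is large. Theorem~\ref{thm:main} follows.

\section{Proof of the Communication Lower Bound}\label{sec:comm}
We prove Lemma~\ref{lem:comm} in three steps.
\begin{enumerate}
\item For a single row, phase one tells Alice only $O(q(1+a_1))$ bits about whether the row is a hit (Lemma~\ref{lem:one}).
\item For a single row, detecting hits forces Alice's key to become likely given $Z$ on a constant fraction of hits, whereas this is rare on other inputs (Lemma~\ref{lem:two}). Alice can see when it happens, so she does learn about $H$. Comparing the two steps settles $n=1$.
\item A direct sum argument reduces $n$ rows to one.
\end{enumerate}
We use the following standard inequality three times.

\begin{observation}\label{obs:kl}
Let $\mu,\nu$ be distributions and let $\varphi$ take values in $[0,1]$. If $\E_\nu[\varphi]\le\alpha$, then $\E_\mu[\varphi]\lg(1/\alpha)\le\dkl(\mu\|\nu)+1$.
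\end{observation}
\begin{proof}
Toss a coin with bias $\varphi$. By data processing, $\dkl(\mu\|\nu)$ is at least the divergence between the two resulting coins. That is at least $\E_\mu[\varphi]\lg(1/\alpha)$ minus the entropy of one bit.
\end{proof}

Assume the hypotheses of Lemma~\ref{lem:comm}, at first with $n=1$, and write $Y=(Y(1),\dots,Y(K))$. Let $P_0$ and $P_1$ denote probabilities conditioned on $H=0$ and $H=1$, and let $I_0$ denote mutual information under $P_0$. Since $(Z,\hat H)$ is generated from $(X,Y)$ alone,
\begin{equation}\label{eq:ratio}
P_1(x,y,z,\hat h)=P_0(x,y,z,\hat h)\cdot\frac UK\,|\{f:y(f)=x\}|.
\end{equation}
Under $P_0$, the inputs $X$ and $Y$ are independent and uniform. By the factorization, they stay independent given $Z_1$, and also given $Z$. Their independence and $\Pr[H=0]\ge1/2$ imply
\begin{equation}\label{eq:info}
I_0(X;Z_1)\le2a_1,\qquad I_0(Y;Z_1)\le2b_1,\qquad I_0(X;Z)\le2(a_1+a_2).
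\end{equation}

\begin{lemma}\label{lem:one}
For $n=1$, we have $I(H;X,Z_1)\le q(4a_1+2)$.
\end{lemma}
\begin{proof}
Let $\rho_z(x)=\frac1K\sum_fP_0(Y(f)=x\mid Z_1=z)$, and let $u$ be the uniform distribution on $[U]$. By convexity, the independence of the entries of $Y$, and~\eqref{eq:info},
\[
\E_{z\sim P_0}\dkl(\rho_z\|u)\le\frac1K\sum_fI_0(Y(f);Z_1)\le\frac{2b_1}K\le2q^2.
\]
By the inequalities of Pinsker and Jensen, the expected total variation distance between $\rho_z$ and $u$ is at most $q$. Equivalently, the function $\varphi(x,z)=\max\{0,1-U\rho_z(x)\}$ has mean at most $q$ when $x\sim u$ and $z\sim P_0$ are independent.

Let $\theta$ be the mean of $\varphi(X,Z_1)$ under $P_0$. Observation~\ref{obs:kl} gives $\theta\lg(1/q)\le I_0(X;Z_1)+1\le2a_1+1$. By~\eqref{eq:ratio} and conditional independence, $P_1(x,z)=P_0(x,z)\,U\rho_z(x)$. So $\theta$ is exactly the total variation distance between the laws of $(X,Z_1)$ under $P_0$ and $P_1$.

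These two laws are therefore mixtures with a common component of weight $1-\theta$. The choice of component is independent of $H$, and the common component reveals nothing about $H$. Hence $I(H;X,Z_1)\le\theta\,\Ent(H)\le2\theta q\lg(1/q)\le q(4a_1+2)$.
\end{proof}

\begin{lemma}\label{lem:two}
For $n=1$, let $\mathcal E$ be the set of pairs $(x,z)$ with $P_0(X=x\mid Z=z)>1/(U\sqrt\gamma)$. Then
\[
P_0(\mathcal E)\le\frac{4(a_1+a_2)+2}{\lg(1/\gamma)}\qquad\text{and}\qquad P_1(\mathcal E)\ge\frac1{10}.
\]
\end{lemma}
\begin{proof}
For each $z$, at most $U\sqrt\gamma$ keys $x$ have $(x,z)\in\mathcal E$. So $\mathcal E$ has probability at most $\sqrt\gamma$ when $x$ is uniform and independent of $z$. Observation~\ref{obs:kl} and~\eqref{eq:info} give the first bound.

Under $P_0$ and given $Z$, the key $X$ is independent of $(Y,\hat H)$. By~\eqref{eq:ratio},
\[
\begin{aligned}
P_1(\hat H=1,\ (X,Z)\notin\mathcal E)&=\sum_{y,z}P_0(y,z,\hat H=1)\cdot\frac UK\sum_{f:\,(y(f),z)\notin\mathcal E}P_0(X=y(f)\mid Z=z)\\
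&\le P_0(\hat H=1)/\sqrt\gamma\ \le\ \sqrt\gamma\ \le\ 1/10.
\end{aligned}
\]
Since $P_1(\hat H=1)\ge1/5$, the second bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comm}]
First let $n=1$, and let $\alpha$ be the left-hand side of the claimed inequality. Let $\nu$ be the law of $(X,Z)$ and $\mu$ its law given $H=1$. Lemma~\ref{lem:one} gives
\[
q\,\dkl(\mu\|\nu)\le I(H;X,Z)=I(H;X,Z_1)+I(H;Z_2\mid X,Z_1)\le q(4a_1+2)+b_2.
\]
Lemma~\ref{lem:two} gives $\nu(\mathcal E)\le\alpha$ and $\mu(\mathcal E)\ge1/10$. We may assume $\alpha<1$. Observation~\ref{obs:kl} then yields $\lg(1/\alpha)\le10(4a_1+3+b_2/q)$, which implies the claim.

For general $n$ we use the embedding of~\cite{BBCR10,BR11}. Let $V_j=(Y_j,H_j)$ and $D_j=(X_{<j},V_{>j})$. Given $(D_j,X_j,V_j)$, the remaining variables $X_{>j}$ and $V_{<j}$ are independent, and their laws depend only on $D_j$. Let $Z^*$ be $Z_1$, $Z$ or a constant. Averaging the factorization over $X_{>j}$ and $V_{<j}$, and then using Bayes' rule, shows:
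\begin{itemize}
\item[(a)] $\Pr[Z^*=z\mid D_j,X_j,V_j]$ is a function of $(z,D_j,X_j)$ times a function of $(z,D_j,Y_j)$.
\item[(b)] Given $(D_j,X_j,V_j,Z^*)$, the law of $X_{>j}$ depends only on $(D_j,X_j,Z^*)$, and the law of $V_{<j}$ depends only on $(D_j,Y_j,Z^*)$.
\end{itemize}
Let $J$ be uniform in $[n]$. The pair $(J,D_J)$ is independent of $(X_J,V_J)$. So by (a), $Z_1'=(J,D_J,Z_1)$ and $Z_2'=Z_2$ form a two-phase pseudotranscript $Z'$ for the single row $(X_J,Y_J,H_J)$. By (b), Bob can sample $Y_{<J}$ from its correct conditional law knowing only $(Y_J,Z')$, and then compute $\hat H_J$. Thus $Z'$ detects hits with error $\gamma$.

It remains to bound its information cost. Let $Z_{<1}$ be a constant and $Z_{<2}=Z_1$. For $k\in\{1,2\}$, (b) gives
\[
\begin{aligned}
I(X_j;Z_k\mid V_j,D_j,Z_{<k})&\le I(X_j;Z_k,V_{<j}\mid V_j,D_j,Z_{<k})=I(X_j;Z_k\mid V,X_{<j},Z_{<k}),\\
I(V_j;Z_k\mid X_j,D_j,Z_{<k})&\le I(V_j;Z_k,X_{>j}\mid X_j,D_j,Z_{<k})=I(V_j;Z_k\mid X,V_{>j},Z_{<k}).
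\end{aligned}
\]
By the chain rule, the right-hand sides sum over $j$ to at most $a_kn$ and $b_kn$. Hence $Z'$ has information cost $(a_1,b_1,a_2,b_2)$, and the case $n=1$ applies.
\end{proof}

\section{A Matching Priority Queue}\label{sec:upper}
We now prove Theorem~\ref{thm:upper}. Of the notation of the last two sections we keep only $L$ and $\xi$, and we write $\sigma=(1/B)\lg_{M/B}N$. We may assume $L\ge\sqrt{\lg N}$. Otherwise we use only $N/2^{\sqrt{\lg N}}$ words of main memory, for which the claimed cost is $O(1/B)$. Thus $\Gamma=\Theta(\lg(1+\xi)/\lg L)$.

If $\xi>L^{0.05}$, then $\Gamma=\Omega(1)$ and a folklore solution suffices. Every Insert and DecreaseKey adds a time-stamped entry to the queue of~\cite{FJKT99}, which has cost $O(\sigma)$. An array stores the last extraction time of each key, and ExtractMin skips entries older than that.

So assume $\xi\le L^{0.05}$. Then
\begin{equation}\label{eq:cheap}
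\frac{L^{1.9}}{Bw}=\frac{\xi}{L^{0.1}}=O(\Gamma),
\end{equation}
which means that we can afford to scan $O(L^{1.9})$ bits per operation. The plan is to find obsolete entries by scanning fingerprints, and to fetch only $O(1)$ full keys per operation to confirm the matches.

\subsection{Reduction to a Lazy Queue}
A \emph{lazy queue} stores totally ordered \emph{records}, each consisting of a key and a \emph{name}. Push adds a record. Kill($k$) makes all currently stored records with key $k$ \emph{dead}. Pop removes the smallest record, dead or not, and reports it with its status.

\begin{lemma}\label{lem:lazy}
With $O(N/B)$ I/Os and $o(M)$ words of main memory, $N$ priority queue operations reduce deterministically to at most $2N$ lazy queue operations, in which names have $O(L)$ bits and records can be compared without I/Os.
\end{lemma}
\begin{proof}
Assume $\eps\le1/2$. If $L>(\eps/4)\lg N$, let the name be the pair (priority, time). Insert and DecreaseKey push a record. ExtractMin pops until it finds a live record and then kills its key.

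Otherwise let $R=N/M\le N^{\eps/4}$ and $g=\lceil M/R^3\rceil\ge B$. We collect the arguments of Insert and DecreaseKey in a buffer in main memory, keeping the smallest entry for each key. When the buffer has $\lceil R^2\rceil g$ entries, we empty it, sort this \emph{batch} by priority, and write it to disk in \emph{packets} of $g$ consecutive entries. We push each key with the serial number of its packet as its name. Records are ordered by the least priority in their packet, then by name, then by key. The least priorities of the at most $R^4=o(M)$ packets stay in main memory.

ExtractMin opens the first unopened packet for as long as its least priority is below that of all entries in main memory. To open it, we read it, obtain its records by $g$ Pops, and keep its live entries in main memory, outside the buffer. We then report the smallest entry in main memory, discard all entries there with the same key, and kill that key. When a packet is opened, no entry from an earlier packet of its batch is left in main memory. There are at most $R^2$ batches, so $O(R^2g)=o(M)$ words suffice.
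\end{proof}

\subsection{Lists, Fingerprints and Sparse Reads}
Let $\beta=\Theta(L^{0.1})$ be a power of two, and let $\Delta$ be a power of $\beta$ with $\lambda:=\lg\Delta=\Theta(L^{1/4})$. Choose a prime $P\in(N,2N]$ and a uniformly random invertible affine map $\pi$ modulo $P$. The \emph{fingerprint} of $k$ with range $\Phi$ is $\lfloor\Phi\pi(k)/P\rfloor$. Two distinct keys have the same fingerprint with probability at most $(\lceil P/\Phi\rceil-1)/(P-1)\le1/\Phi$.

All lists are sorted by $\pi(k)$, and hence also by fingerprint, and store the gaps between consecutive values. For every $D\ge2$, a sorted list of $\ell$ values from a range of size $\Phi$ then takes
\begin{equation}\label{eq:gaps}
O(\ell\lg D+\Phi/D)\ \text{ bits.}
\end{equation}
We can merge $\Delta^{O(1)}$ lists, tagging each entry with its source and breaking ties by a prescribed order on the sources. We can also distribute one list stably into $\Delta^{O(1)}$ lists. With fan-in $\Theta(M/B)$, either task transfers each entry $\phi=O(1+\lambda/\lg(M/B))$ times.

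The next lemma accounts for the outer logarithm in $\Gamma$.

\begin{lemma}\label{lem:sparse}
An array of $\ell$ entries of $O(L)$ bits can be stored using $O(L^{0.1}(1+\ell L/(Bw)))$ I/Os, so that any $s$ of its entries can be read in order with $O(1+\Gamma s+\Gamma\ell\lg L/L)$ I/Os.
\end{lemma}
\begin{proof}
If $\xi\le1$, store the array as it is and scan all of it. This takes $O(1+\ell\xi/L)$ I/Os, and $\xi=O(\Gamma\lg L)$.

If $\xi>1$, let $d=\lfloor\lg L/(10\lg(3\lceil\xi\rceil))\rfloor$. Then $d\ge1$ and $d=\Theta(1/\Gamma)$. Cut the array into slices of $\Theta(Bw/(dL))$ entries, so that $d$ slices fit in a block. This is possible since $Bw\ge L^{1.95}$. Form groups of $d\lceil\xi\rceil$ consecutive slices, that is, of $\Theta(L)$ entries. For every set of $d$ slices in a group, write one block holding them. A group has at most $(3\lceil\xi\rceil)^d\le L^{0.1}$ such blocks, each built by one scan of the group. Any $s'$ entries of a group are covered by $\lceil s'/d\rceil$ blocks. So a read takes $O(s/d+1+\ell/L)$ I/Os, and $1=O(\Gamma\lg L)$.
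\end{proof}

\subsection{The Data Structure}
Pad the sequence of lazy operations to a power of two below $4N$, and build a complete $\Delta$-ary tree over it. The \emph{length} of a node is its number of operations. We choose the height so that the leaves have length $n_0\in[n_{\min},\Delta n_{\min})$, where $n_{\min}=\max\{M/\Delta^2,B\Delta^c\}$ and $c$ is a constant fixed later. The height is $O(L/\lambda)$.

Each record carries a flag for being dead. A node of length $\ell$ receives a list of at most $4\ell$ records that includes the $\ell$ smallest ones in the queue, or all of them if there are fewer. This is enough to answer its Pops. It returns the at most $5\ell$ records that it received or pushed and did not pop, and the set of keys that it killed. Flags must be correct whenever records are received or returned.

\paragraph{Leaves.}
If $n_0\le M/\Delta$, a leaf works in main memory. Otherwise $M$ and $n_0$ are both at most $B\Delta^{c+2}$, and we halve the leaf recursively until it fits in main memory. A piece of length $\ell$ treats its halves in turn. It selects its $\ell/2$ smallest records and passes them down. It then flags the retained records using the returned keys, and merges them with the returned records. With linear-I/O selection this takes $O(\ell/B)$ I/Os. There are $O(\lambda)$ levels, so the cost per operation is $O(\lambda/B)$. This is $O(\sigma)$ because $\lg(M/B)=O(\lambda)$.

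\paragraph{Chunks.}
Consider an internal node whose children have length $n$. It works in steps $a=1,\dots,\Delta$, one for each child, and uses fingerprints with range $\Phi=\Delta^2n$.

Every list of records that arrives from the parent or from a child is cut into \emph{chunks} of consecutive rank. Each chunk has between $n/\Delta$ and $2n/\Delta$ records, except that the last may have fewer. We find the splitters from a uniform sample of $\Delta^5$ records and retry on failure. By Hoeffding's inequality an attempt succeeds with probability at least $1/2$. The \emph{birth} of a chunk is $0$ if it came from the parent and $a$ if it came from child $a$. With each chunk we store the fingerprints of its unflagged records as a separate list, and an initially empty \emph{mailbox}. In total the node creates $O(\Delta^2)$ chunks holding at most $9\Delta n$ records.

The chunks currently held form the \emph{pool}, ordered by their smallest records. At the start of a step, the pool contains the $n$ smallest records of the queue, and these lie in its first $2\Delta$ chunks. Indeed, the chunks containing them form a prefix of the pool. Apart from one chunk for each of the at most $\Delta$ lists, every chunk in this prefix contains at least $n/\Delta$ of them.

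\paragraph{Signals.}
A \emph{signal} $(k,\tau)$ says that child $\tau$ killed $k$. We call $\tau$ its \emph{stamp}. The signal \emph{applies} to the records with key $k$ in chunks born before $\tau$, all of which are dead. Step $a$ has three parts.
\begin{enumerate}
\item \emph{Hand down.} Remove the first $2\Delta$ chunks from the pool. Flag each of their records to which a signal in any of their mailboxes applies. Merge the records and run child $a$ on them.
\item \emph{Collect.} Add the returned records to the pool as new chunks, and save the returned set $K_a$ of killed keys. Let $G_a$ consist of the signals $(k,a)$ for $k\in K_a$ and the signals from the mailboxes just removed, keeping only the largest stamp for each key. All signals of $G_a$ are initially \emph{waiting}.
\item \emph{Match.} Let $\beta^i$ be the largest power of $\beta$ dividing $a$. Compare the waiting signals of $G_{a-\beta^i+1},\dots,G_a$ with the first $2\Delta\beta^{i+1}$ chunks. If one of these chunks was born before $\tau$ and lists the fingerprint of $k$, then $(k,\tau)$ stops waiting and is \emph{delivered} to the mailbox of the first such chunk.
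\end{enumerate}
After the last step, the node merges the remaining chunks with $K_1,\dots,K_\Delta$, sets their flags exactly, and returns them together with $\bigcup_aK_a$.

Signals with different stamps are kept in different lists. Each list of $G_a$ is stored in two parts. The first is a list of fingerprints with waiting bits. The second is an array, stored by Lemma~\ref{lem:sparse}, giving the offset of each $\pi(k)$ among the values with its fingerprint. An offset has $O(L)$ bits because $\Phi\ge M$.

Parts 1 and 2 take an expected constant number of merges, scans and distributions. For part 3 we merge only fingerprint lists. We break ties by increasing birth or stamp, putting signals first when these are equal. One scan, which remembers the first chunk in pool order seen with the current fingerprint, then labels each signal with its destination. We distribute the signals back to their lists, read the offsets of the delivered ones, and distribute these signals to the mailboxes.

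\subsection{Analysis}
\begin{lemma}
The records handed to each child have correct flags.
\end{lemma}
\begin{proof}
By induction on time, the flags of a chunk are correct at its birth, and only dead records are ever flagged. Suppose chunk $C$ is removed in step $a$ and has a dead record that is not yet flagged. Its key was killed by a child after the birth of $C$, so some $G_{a'}$ with $a'<a$ contains a signal that applies to it. Take the largest such $a'$. Then $C$ was born before step $a'$.

Let $\beta^i$ be the largest power of $\beta$ with a multiple in $[a',a-1]$, and let $a^*$ be the smallest such multiple. Then $a^*-\beta^i<a'$ and $a-a^*\le\beta^{i+1}$. Each step removes at most $2\Delta$ chunks, so $C$ is among the first $2\Delta\beta^{i+1}$ chunks during the matching of step $a^*$. Hence the signal is delivered in step $a^*$ at the latest. Every matching examines a prefix of the pool, so the signal goes to $C$ or to a chunk preceding $C$.

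That chunk is removed in some step $a''$ with $a'<a''\le a$. If $a''<a$, then $G_{a''}$ contains a signal that applies to the record, contrary to the choice of $a'$. So $a''=a$ and the record is flagged.
\end{proof}

\begin{lemma}\label{lem:deliver}
The expected number of deliveries, over all nodes, is $O(N)$.
\end{lemma}
\begin{proof}
Fix a node and a key $k$ killed in it. Let $d_k\ge1$ be the number of children that kill $k$, and let $c_k$ be the number of chunks that receive a signal with key $k$. At most $d_k+c_k$ of the sets $G_a$ contain $k$, and each causes at most one delivery of $k$. There is none if $c_k=0$. So $k$ is delivered at most $(d_k-1)+2c_k$ times.

We have $\sum_k(d_k-1)=\sum_a|K_a|-|\bigcup_aK_a|$. Over all nodes this telescopes to at most the number of Kills.

Now consider a key $k$ and a chunk counted by $c_k$. If the chunk has an unflagged record with key $k$, then this node flags that record. This happens once per record in the whole execution. Otherwise the chunk has a record with a different key and the same fingerprint. The sets $K_a$ and the contents of the chunks are independent of $\pi$, since flags are always correct and samples are uniform. The expected number of such collisions in the node is thus at most $\Delta n\cdot9\Delta n/\Phi=9n$. This sums to $O(N/\Delta)$ at each height, and the height is less than $\Delta$.
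\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We add up the expected I/Os at internal nodes. Choose $c$ so that each step scans at most $\Delta^c$ lists and spends at most $\Delta^c$ I/Os on samples, bookkeeping and partially filled blocks, in expectation. These counts do not depend on $n$. There are $O(N/n_0)$ steps, so this overhead is $O(N/B)$ in total.

Apply~\eqref{eq:gaps} with $D$ equal to the size of the range times $\Delta^c/n$. The additive terms then amount to $O(n)$ bits per step, or $O(L)$ bits per operation overall. A tagged fingerprint takes $O(\lambda)$ bits, and a full record or signal takes $O(L)$ bits. By Lemma~\ref{lem:deliver}, the nodes of each height handle $O(N)$ records and signals in expectation. Four costs remain.
\begin{itemize}
\item \emph{Moving records and signals} takes $O((L/\lambda)L\phi)=O(L^{1.75}+L^2/\lg(M/B))$ bits per operation. By~\eqref{eq:cheap} and $L\le\lg N\le w$, this is $O(\Gamma+\sigma)$ I/Os.
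\item \emph{Writing the arrays} takes $O((L/\lambda)L^{1.1})=O(L^{1.85})$ bits per operation, which is $O(\Gamma)$ I/Os.
\item \emph{Matching.} There are $O(L/\lg L)$ choices of a height and an exponent $i$. For each choice, every set $G_a$ at that height takes part in at most one matching, and $O(\beta N)$ fingerprints of chunks are read. This gives $O(L\beta\lambda\phi)=O(L^{1.6})$ bits per operation, which is again $O(\Gamma)$ I/Os.
\item \emph{Reading offsets.} Summed over all matchings, the arrays accessed have expected length $O(NL/\lg L)$, and an expected $O(N)$ entries are read. By Lemma~\ref{lem:sparse} this takes $O(\Gamma N)$ I/Os beyond the overhead above.
\end{itemize}
Together with the leaves and Lemma~\ref{lem:lazy}, the cost is $O(\sigma+\Gamma)$.
\end{proof}

\end{document}
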